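# A proof of the Zigzag Conjecture for the chromatic number of a random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of the fluctuations of $\chi(G(n,1/2))$, up to a factor $n^{o(1)}$, along the full sequence of integers. It oscillates between $n^{1/4+o(1)}$ and $n^{1/2+o(1)}$, as conjectured by Bollobás, Heckel, Morris, Panagiotou, Riordan and Smith. In particular, every interval of length $n^{1/4-\varepsilon}$ contains the chromatic number with probability $o(1)$. This answers Bollobás's non-concentration question for all large $n$.

## 1. Introduction

Let $G\sim G(n,1/2)$ and $\chi=\chi(G)$. Erdős and Bollobás asked how much $\chi$ varies. Bollobás [3] asked whether there is a function $f(n)\to\infty$ such that, for all large $n$, the chromatic number of $G(n,\lfloor\frac12\binom n2\rfloor)$ misses any given interval of length $f(n)$ with probability at least $1/2$. Heckel [5] showed that the answer is negative for the equitable chromatic number. For $\chi$ itself, the best previous results are as follows.

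- **Upper bounds.** Shamir and Spencer [14] proved concentration on about $\sqrt n$ values, and Alon [1, §7.9] improved this to about $\sqrt n/\log n$. Morris and Riordan, building on work of Bollobás, Morris and Smith, have announced a bound $n^{1/3+o(1)}$ for certain $n$ [12].
- **Lower bounds.** Heckel [7] proved that the width is at least $n^{1/4-o(1)}$ for infinitely many $n$. Heckel and Riordan [9] improved this to $n^{1/2-o(1)}$ and, using work of Heckel and Panagiotou [8], to order $\sqrt n\log\log n/\log^3n$. These results concern unspecified subsequences. As noted in [9], they allow one-point concentration for all other $n$.

Yan [15] recently determined the fluctuations in a different regime, where the edge probability tends to $1$ polynomially fast.

Put
$$\mu_t=\binom nt2^{-\binom t2},\qquad \alpha_0=2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1.$$
Define $\theta(n)$ by $\mu_{\lfloor\alpha_0\rfloor}=n^{\theta(n)}$, and set
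$$\lambda(n)=\tfrac12\max\{\theta(n),\,1-\theta(n)\}.$$
The Zigzag Conjecture [9, §1.3.1] states that $\chi$ lies with high probability (whp) in an interval of length $n^{\lambda(n)+o(1)}$, and that every interval of length $n^{\lambda(n)-\varepsilon}$ has probability $o(1)$. We prove both halves.

**Theorem 1.** *As $n\to\infty$ through all integers:*

*(a) $\operatorname{Var}\chi\le n^{2\lambda(n)+o(1)}$;*

*(b) for every fixed $\varepsilon>0$, $\ \sup_s\mathbb P\big(s\le\chi\le s+n^{\lambda(n)-\varepsilon}\big)\to0$.*

By Chebyshev's inequality this gives the conjecture, and also $\operatorname{Var}\chi=n^{2\lambda(n)+o(1)}$. Since $\lambda(n)\ge1/4$, the following corollary answers Bollobás's question with $f(n)=n^{1/4-\varepsilon}$, and shows that the exponent $1/4$ is optimal.

**Corollary 2.** *Both halves of the Zigzag Conjecture also hold for $G(n,\lfloor\frac12\binom n2\rfloor)$.*

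We do not address the finer conjectures of [9] on logarithmic factors and asymptotic normality.

### Method

The proof has three parts.

1. An entropy inequality bounds $\operatorname{Var}\chi$ by the logarithm of the expected number of colourings with the same class sizes as an optimal one (Proposition 3). So it suffices to locate $\chi$ to within the *square* of the desired width.
2. A weighted count $Y_k(G)$ of packings of the largest independent sets controls $k$-colourability with an error smaller than $n^{1/4}$ (Theorem 9). We choose the large colour classes from $G$ itself and plant only the small ones. Harris's inequality then removes the large classes from the second moment.
3. It follows that near-optimal colourings are few, and that each uses many large independent sets. We can destroy all of them by a perturbation that hardly changes the law of $G$.

Several ideas come from earlier work. The planting argument adapts the proof by Mossel, Niles-Weed, Sun and Zadik [10] of the spread lemma [2, 4]. The analysis of optimal class sizes, and the division of overlaps into three ranges, follow [5, 6, 8, 9]; see also [11]. Changing $o(\sqrt{\mu_t})$ independent $t$-sets without being detected is the idea behind [7, 9]. Proposition 3 has a Gaussian analogue, which follows from a convexity theorem of W.-K. Chen; see [13, §4].

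### Conventions and quoted results

Logarithms are natural unless a base is shown. We use Harris's inequality, Pinsker's inequality, the standard estimate $\mu_t=n^{\alpha_0-t+o(1)}$ for $t=\alpha_0+O(1)$, and two theorems:

- Shamir and Spencer [14]: $\mathbb P(|\chi-\mathbb E\chi|>y\sqrt n)\le2e^{-y^2/2}$ for all $y>0$.
- Heckel [6]: whp $n/\chi=2\log_2n-2\log_2\log_2n-2+o(1)$.

A *family* is an unordered collection of disjoint nonempty vertex sets. Its *profile* records how many members it has of each size. For a family $\pi$, let $E(\pi)$ be the set of pairs lying inside members, and let $e(\pi)=|E(\pi)|$. The family is *independent* in a graph if no pair of $E(\pi)$ is an edge, and $I_\pi$ is the indicator of this event. A colouring is an independent partition. Write $\mathbb P_\pi$ for the law of $G\setminus E(\pi)$.

To prove an estimate uniformly in some parameters, we take an arbitrary sequence of parameter values and pass to subsequences as needed.

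## 2. A variance inequality

For a partition $\pi$, let $\mathcal A(\pi)$ be the expected number of colourings of $G$ with the profile of $\pi$. Fix an optimal colouring $\pi^*=\pi^*(G)$ of every graph.

**Proposition 3.** $\operatorname{Var}\chi\le2\,\mathbb E\log\mathcal A(\pi^*)+6\sqrt n$.

*Proof.* Choose uniformly one of the at most $e^{3\sqrt n}$ profiles of partitions, then a uniform partition $\pi$ with that profile, and then a graph from $\mathbb P_\pi$. Let $\mathbb Q$ be the joint law of the partition and the graph. The relative entropy $\mathcal D$ of the law of $(\pi^*,G)$ with respect to $\mathbb Q$ satisfies
$$\mathcal D\le\mathbb E\log\mathcal A(\pi^*)+3\sqrt n.$$

List the vertex pairs as $e_1,e_2,\dots$. Let $\mathcal F_i$ record which of the first $i$ are edges, and put $v_i=\mathbb P(e_i\in E(\pi^*)\mid\mathcal F_{i-1})$. Apply the chain rule, revealing the partition first. Pinsker's inequality, followed by Jensen's inequality conditional on $\mathcal F_{i-1}$, gives
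$$\mathcal D\ge2\sum_i\mathbb E\Big(\mathbb P(e_i\in G\mid\pi^*,\mathcal F_{i-1})-\tfrac12\mathbf 1_{e_i\notin E(\pi^*)}\Big)^2\ge\tfrac12\sum_i\mathbb Ev_i^2.$$

Let $u_i$ be the probability, given $\mathcal F_{i-1}$, that $\chi(G+e_i)>\chi(G-e_i)$. This event is independent of whether $e_i\in G$. If it holds and $e_i\notin G$, then $e_i\in E(\pi^*)$. Hence $u_i\le2v_i$. The edge-exposure martingale of $\chi$ has increments $\pm u_i/2$, so $\operatorname{Var}\chi=\frac14\sum_i\mathbb Eu_i^2\le2\mathcal D$. ∎

## 3. First moments

### 3.1 Parameters

Let $a$ be the integer with $\alpha_0-1-a\in(-0.245,0.755]$. By passing to subsequences, we may assume that this quantity converges to a constant $x$. Then $\lambda(n)\to\lambda$, where
$$2\lambda=\max\{x,\,1-|x|\},\qquad\text{and}\qquad\mu_{a-i}=n^{1+x+i+o(1)}\ \text{ for each fixed } i.$$
Put
$$c=\frac2{\log2},\quad d=c-x>2.13,\quad N=\frac na,\quad q_t=\frac{2^{-\binom t2}}{t!},\quad\mu_t(u)=(u)_t\,q_t,$$
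where $(u)_t$ is the falling factorial. Note that $a\sim c\log n$. For $0\le\rho\le1$ let
$$\psi(\rho)=\rho+(1-\rho)\log(1-\rho)=\sum_{i\ge2}\frac{\rho^i}{i(i-1)}.$$
The series shows that $\psi(\rho)\le\rho^2$ and $\rho\psi'(\rho)\ge2\psi(\rho)$.

Let $\mathcal K=\{k_-,\dots,k_+\}$ be the set of integers within $3\sqrt n\log n$ of $\mathbb E\chi$. The two quoted theorems give $n/k=a-d+o(1)$ for $k\in\mathcal K$. For these $k$, by convexity, the expected number of $k$-colourings is at most
$$\frac{k^n}{k!}\,2^{-n(n/k-1)/2}=e^{o(n)}.\tag{1}$$

### 3.2 Packings

A *packing* is a family whose members have size $a$ or $a+1$. It has *type* $(j,\ell)$ if it has $j$ members of size $a$ and $\ell$ of size $a+1$. Let $Z_{j,\ell}$ be the expected number of independent packings of this type, and let $Z_j=Z_{j,0}$. By Stirling's formula,
$$\log Z_j=\frac nc\big(x\kappa-c\psi(\kappa)\big)+o(n),\qquad\kappa=j/N.$$

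If $x>0$, let $\kappa^*$ be the positive root of $x\kappa=c\psi(\kappa)$. Then $\kappa^*<1/2$, since $2c\psi(1/2)>0.88$. Also
$$-c\log(1-\kappa^*)=c\psi'(\kappa^*)\ge2x.\tag{2}$$
Therefore, whenever $j/N\to\kappa^*$,
$$\mu_a(n-aj)\le n^{1-x+o(1)},\qquad\frac{Z_{j+1}}{Z_j}=\frac{\mu_a(n-aj)}{j+1}\le n^{-x+o(1)}.\tag{3}$$
If $x\le0$, put $\kappa^*=0$. Define an integer $j^+$ as follows.

- If $x>0$, let $j^+-1$ be the largest $j$ with $Z_j\ge1$.
- If $x<0$, let $j^+=\lceil3\mu_a\rceil$.
- If $x=0$, choose $j^+=o(N)$ with $Z_{j^++1}\to0$.

In all cases $j^+/N\to\kappa^*$. Let $\ell^+=\lceil3\mu_{a+1}+\log^2n\rceil$.

Let $\mathcal T$ be the event that $|\chi-\mathbb E\chi|\le\sqrt n\log n$, that there is no independent $(a+2)$-set, and that every independent packing has at most $j^+$ members, of which at most $\ell^+$ have size $a+1$. Any independent packing can be shrunk to one consisting of equally many $a$-sets. So Markov's inequality, (3) and the bound $Z_{j,\ell}\le\mu_a^j\mu_{a+1}^\ell/(j!\,\ell!)$ give
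$$\mathbb P(\mathcal T^c)=o(1),\qquad\text{and}\qquad\mathbb P(\mathcal T^c)\le n^{2\lambda-1+o(1)}\ \text{ if }x\ne0.\tag{4}$$

Set $J=\min\{j^+,\lfloor0.08N\rfloor\}$. Let $\mathcal M$ be the set of packings whose type satisfies $j+\ell\le J$ and $\ell\le\ell^+$. Put
$$\omega=-c\log\big(1-\min\{\kappa^*,0.08\}\big).$$
If $M\in\mathcal M$ leaves $u$ vertices uncovered, then
$$(n/u)^{a+1}\le n^{\omega+o(1)};\qquad\text{moreover}\quad\omega<0.241,\quad\omega-x\le0.245.\tag{5}$$
The constants were chosen to keep these last two numbers below $1/4$.

### 3.3 The small classes

Consider partitions of a $u$-set into $m$ classes of size less than $a$. If $s_i$ classes have size $a-i$, the expected number of independent partitions with this profile is
$$u!\prod_{i\ge1}\frac{q_{a-i}^{s_i}}{s_i!}.$$
Let $B(u,m)$ be the maximum of this expression over profiles, and fix a maximizing profile for each $(u,m)$.

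Define $F(\tau)=\sum_{i\ge0}\tau^i2^{-\binom i2}$ and $f(\tau)=\tau F'(\tau)/F(\tau)$. Both functions are strictly increasing, and
$$F(1.25)=3.316\ldots,\quad f(1.25)=1.119\ldots,\quad F(1.5)=4.133\ldots,\quad f(1.5)=1.299\ldots\tag{6}$$

**Lemma 4.** *Suppose that $0.4n\le u\le n$ and $a-u/m\to d'\in[2,10]$. Let $(s_i)$ be the maximizing profile, and define $\tau$ by $f(\tau)=d'-1$.*

*(i) $s_i\le m\,2^{-i^2/2+O(i)}$. In particular, every class has size at least $a-a^{2/3}$.*

*(ii) $s_i/m\to p_i:=\tau^{i-1}2^{-\binom{i-1}2}/F(\tau)$ for each fixed $i$.*

*(iii) We have*
$$\frac{B(u-a,m-1)}{B(u,m)}\sim\frac m{2\tau F(\tau)\mu_a(u)},\qquad\frac{B(u-a-1,m-1)}{B(u,m)}=\Theta\Big(\frac N{\mu_{a+1}(u)}\Big),$$
*and $B(u,m+1)/B(u,m)=2^{(1/2+o(1))a^2}$.*

*Proof.* We use $q_{t+1}/q_t=2^{-t}/(t+1)$ throughout.

(i) Some $i_0=O(1)$ has $s_{i_0}=\Omega(m)$. For $i\ge i_0+3$, move a vertex from a class of size $a-i_0$ to a class of size $a-i$. Maximality gives
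$$s_{i_0}s_i\,2^{i-i_0-1}\le(s_{i_0+1}+1)(s_{i-1}+1).$$
Thus $s_i\le C2^{-i}(s_{i-1}+1)$ for a constant $C$. Since the $s_i$ are integers, $s_i\le2C2^{-i}s_{i-1}$ once $2^i>C$. Iterating proves (i).

(ii) By (i), any subsequential limit $(p_i)$ of $(s_i/m)$ is a probability distribution with mean $d'$. For $i\ge2$, exchange two classes of size $a-i$ for classes of sizes $a-i\pm1$, or conversely. Maximality gives $p_{i-1}p_{i+1}=p_i^2/2$. Since $d'>1$, some $p_i$ with $i\ge2$ is positive, and hence all are. The recurrence and the mean now determine $(p_i)$.

(iii) For the three ratios, make the following replacements respectively:

- two classes of size $a-1$ by one of size $a-2$;
- three classes of size $a-1$ by two of size $a-2$;
- $a-2$ classes of size $a-1$ by $a-1$ classes of size $a-2$.

By (ii), these multiply the expectation by the stated factors. For instance, the first factor is $(1+o(1))s_1^2/(2s_2\mu_a(u))$. This proves the lower bounds. The reverse replacements, applied to the maximizing profile of the numerator, prove the upper bounds. ∎

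For $k\in\mathcal K$ and a packing $M$ of type $(j,\ell)$, define
$$B_k(M)=B\big(n-aj-(a+1)\ell,\ k-j-\ell\big),\qquad A_k(j,\ell)=Z_{j,\ell}\,B_k(M).$$
Our main random variable is
$$Y_k(G)=\sum_{M\in\mathcal M}B_k(M)\,I_M(G).$$
It is positive, because $\mathcal M$ contains the empty packing. It is a decreasing function of the edge set.

The *large part* of a colouring consists of its classes of size at least $a$. There are at most $\Pi=(n+1)^{a+1}=e^{O(\log^2n)}$ profiles with all sizes at most $a+1$. So the expected number of $k$-colourings whose large part is a packing of type $(j,\ell)$ is at most $\Pi A_k(j,\ell)$.

If $j\le j^+$, $\ell\le\ell^+$ and $j/N\to\kappa$, then Lemma 4 applies with $m\sim(1-\kappa)N$ and $d'=d/(1-\kappa)$. Hence, uniformly in this range,
$$\frac{A_k(j+1,\ell)}{A_k(j,\ell)}=\Theta\Big(\frac N{j+1}\Big),\qquad\frac{A_k(j,\ell+1)}{A_k(j,\ell)}=\Theta\Big(\frac N{\ell+1}\Big),\tag{7}$$
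$$\frac{A_{k+1}(j,\ell)}{A_k(j,\ell)}=e^{\Theta(\log^2n)},\qquad\frac{Y_{k+1}}{Y_k}=e^{\Theta(\log^2n)}.\tag{8}$$
If $\kappa\ge0.079$, then $d'-1>1.31$, so $\tau>1.5$ by (6). The first ratio in (7) then tends to $(1-\kappa)/(2\kappa\tau F(\tau))<0.95$. Thus
$$A_k(j+1,0)\le0.95\,A_k(j,0)\qquad\text{for }0.079N\le j<j^+.\tag{9}$$
Finally, by Lemma 4(iii) and (5), adding a $t$-set to a packing, while staying in $\mathcal M$, multiplies $B_k(M)$ by at most $z_t$, where
$$z_a=n^{\omega-x+o(1)},\qquad z_{a+1}=n^2.\tag{10}$$

### 3.4 A positivity lemma

Let $0\le\kappa_0\le\min\{\kappa^*,0.08\}$ and $d'=d/(1-\kappa_0)$. With $p_i$ as in Lemma 4, put $\kappa_i=(1-\kappa_0)p_i$ for $i\ge1$, and $K_h=\kappa_0+\dots+\kappa_h$. Then $\sum_{h\ge0}(1-K_h)=d$, so the function
$$g(\rho)=x\rho+\sum_{h\ge0}(\rho-K_h)_+-c\psi(\rho)$$
is continuous on $[0,1]$. It measures the expected number of partial colourings formed by the largest $\rho N$ classes.

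**Lemma 5.** *We have $g\ge0$ on $[0,K_0]$ and $g>0$ on $(K_0,1)$.*

*Proof.* The first claim holds because $K_0\le\kappa^*$. For the second, recall that either $x>0$ and $\kappa_0\le0.08$, or $-0.245\le x\le0$ and $\kappa_0=0$. Since $d'-1>1.13$, (6) gives $\kappa_1\le p_1<0.31$.

The function $g$ is bounded below by each of the concave functions
$$g_1(\rho)=(1+x)\rho-\kappa_0-c\psi(\rho),\qquad g_2(\rho)=g_1(\rho)+\rho-K_1.$$
We have $g_1(K_0)\ge0$ and $K_1<0.4$. Since $c\psi(0.4)<0.27$ and $c\psi(0.6)<0.68$,
$$g_2(0.4)\ge g_1(0.4)\ge0.302-0.27>0,\qquad g_2(0.6)\ge1.04-0.31-0.68>0.$$
Thus $g>0$ on $(K_0,0.6]$.

For the remaining range, the identity $p_{i+1}=\tau2^{1-i}p_i$ and Jensen's inequality give
$$\sum_i2^ip_i=2p_1+4\tau,\qquad2^{-d'}\le\sum_i2^{-i}p_i=\frac{1-p_1}{2\tau}.$$
Hence $\sum_i2^ip_i\le2^{d'+1}$. Since $d'-d\le0.08c/0.92<0.251$, we obtain $\sum_{i\ge0}2^{i-d}\kappa_i<2.4$.

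Let $Q(s)=|\{h:K_h<s\}|$ be the quantile function of $(\kappa_i)$. Then $\sum_h(\rho-K_h)_+=\int_0^\rho Q$ and $\int_0^1Q=d$. For $0<y\le0.4$, Jensen's inequality gives
$$g(1-y)=2y\log_2\frac1y-\int_{1-y}^1(Q-d)\ \ge\ 2y\log_2\frac1y-y\log_2\frac{2.4}y>0.\qquad∎$$

## 4. Overlaps

In this section all members of families have size at most $a+1$. A *block* of two families is an intersection of size at least two between a member of one and a member of the other. A block is *big* if its size exceeds $0.6a$. Each member contains at most one big block.

Put $T_i=n^2\binom{a+1}i^2/\mu_i$. For every constant $C$ and every fixed integer $h\ge-1$,
$$\sum_{2\le i\le0.6a}C^iT_i\le n^{o(1)},\qquad\sum_{0.6a<i\le a-h}T_i\le n^{1-x-h+o(1)}.\tag{11}$$
Indeed, $T_i\le n^2\big((a+1)^32^{i/2}/n\big)^i$. This is at most $n^{2-i+o(1)}$ for $i\le10$, and at most $n^{2-0.3i}$ for $10<i\le0.6a$. For the second sum, $T_{a-h}=n^{1-x-h+o(1)}$, and $T_{i-1}/T_i\le(a+1)^2n2^{1-i}\le n^{-0.1}$ when $i>0.6a$.

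**Lemma 6.** *Fix a family $\pi$. Let $\pi'$ be a uniformly random family with a given profile inside a given set of $u\ge n/2$ vertices. Let $\beta$ be the number of blocks, and let $\Lambda=2^{|E(\pi)\cap E(\pi')|}$. Put $\nu_i(\pi)=\sum_{S\in\pi}\binom{|S|}i$ and $T_i'=\nu_i(\pi)\nu_i(\pi')/\mu_i\le T_i$.*

*(i) For fixed $\delta>0$,*
$$\log\mathbb E\big[\Lambda e^\beta;\ \text{at most }\delta N\text{ big blocks}\big]\le n^{o(1)}+n^{6\delta}(n/u)^{a+1}\sum_{i>0.6a}T_i'.$$

*(ii) Let $u=n$ and fix $h_0\ge0$. Let $\mathcal B$ be an event prescribing the number of big blocks of each size, with $\rho N\le N$ in total and $o(N)$ of size $a+1$. Suppose that $\rho_hN$ of them have size less than $a-h$. Then*
$$\log\mathbb E[\Lambda;\mathcal B]\le-\frac nc\Big(x\rho+\sum_{0\le h<h_0}\rho_h-c\psi(\rho)\Big)+o(n).$$

*Proof.* Suppose that there are $r_i$ blocks of size $i$, covering $v=\sum ir_i\le u$ vertices. There are at most $\prod_i\nu_i(\pi)^{r_i}/r_i!$ ways to choose them inside $\pi$. The probability that each lies inside a member of $\pi'$ is at most $\prod_i(i!\,\nu_i(\pi'))^{r_i}/(u)_v$. Also $u^v/(u)_v\le e^{u\psi(v/u)}$. So these block counts contribute at most
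$$e^{u\psi(v/u)}\prod_i\frac{\big((n/u)^iT_i'\big)^{r_i}}{r_i!}\tag{12}$$
to $\mathbb E\Lambda$. Write $v=v_1+v_2$, where $v_1$ vertices lie in big blocks.

(i) We have $u\psi(v/u)\le v^2/u\le v_1^2/u+2v_2$ and $v_1/u\le2\delta+o(1)$. Thus $e^{\beta+u\psi(v/u)}$ contributes at most $n^{2c\delta+o(1)}\le n^{6\delta}$ for each big block, and at most $e^{2i+1}$ for each other block of size $i$. Sum over all $(r_i)$ and use (11).

(ii) By uniform continuity, for every $\eta>0$ there is a constant $C$ with $n\psi(v/n)\le n\psi(\rho)+\eta n+Cv_2$ for large $n$. By (11), summing over the numbers of blocks that are not big then costs a factor $\exp(n^{o(1)})$.

For big sizes, (11) gives $T_i\le Nn^{-x-\min\{a-i,h_0\}+o(1)}$. Moreover,
$$\prod_{i>0.6a}\frac{N^{r_i}}{r_i!}\le\frac{(aN)^{\rho N}}{(\rho N)!}\le(ea)^N=e^{o(n)}.$$
Insert these bounds in (12), use $N\log n\sim n/c$, and let $\eta\to0$. ∎

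Given $\pi$, call a set *scattered* if it meets every member of $\pi$ in at most $0.6a$ vertices. A *mutant* is an independent set, of size between $a-a^{2/3}$ and $a+1$, that is neither scattered nor contained in a member of $\pi$.

**Lemma 7.** *The following hold under $\mathbb P_\pi$.*

*(i) The expected number of mutants is at most $n^{o(1)}$.*

*(ii) Let $\xi_v\ge0$ be vertex weights with total $W$ and $\max_v\xi_v\le\eta W$, where $\eta\le n^{-0.7}$. For $t\le a+1$,*
$$\sum_{S\text{ scattered},\ |S|=t}\mathbb P_\pi(S\text{ is independent})\prod_{v\in S}\xi_v\le2W^tq_t.$$
*The sets containing a pair of $E(\pi)$ contribute at most $n^{o(1)}\eta W^tq_t$.*

*Proof.* (i) Consider a mutant of size $t$ with $t-y>0.6a$ vertices in a given member and $y\ge1$ vertices outside it. There are at most $(a+1)^{a+1-t+y}n^y$ choices. None of the $y(t-y)$ pairs between the two parts belongs to $E(\pi)$. Summing over members, the expectation for a given $t$ is at most
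$$n^{1+o(1)}\sum_y\big((a+1)n2^{-(t-y)}\big)^y.$$
The base is $n^{-1+o(1)}$ for $y\le10$, and is always at most $n^{-0.2+o(1)}$. This proves (i).

(ii) Sample $t$ vertices independently with probabilities $\xi_v/W$. The sum equals $W^tq_t$ times the expectation of $2^{\text{number of sampled pairs in }E(\pi)}$, restricted to samples that form a scattered $t$-set. Samples containing no pair of $E(\pi)$ contribute at most $1$. The others contribute at most $\prod_{C\in\pi}(1+\gamma_C)-1$, where
$$\gamma_C=\sum_{2\le i\le0.6a}\big(t\,\xi(C)/W\big)^i2^{\binom i2},\qquad\xi(C)=\sum_{v\in C}\xi_v.$$
Now
$$\sum_C\gamma_C\le t\sum_{2\le i\le0.6a}\big(t(a+1)\eta2^{i/2}\big)^{i-1}\le n^{o(1)}\eta.$$
For the last step, the base is $n^{o(1)}\eta$ when $i\le20$ and is always at most $n^{-0.1+o(1)}$, while $\eta\ge1/n$. ∎

Fix $k\in\mathcal K$. A *candidate* is a partition $\pi=M\cup\sigma$ into $k$ classes, where $M\in\mathcal M$ and $\sigma$ has the maximizing profile for $B_k(M)$.

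**Lemma 8.** *There is a constant $0<\delta\le10^{-5}$ such that the following holds uniformly over candidates $\pi$. With $\mathbb P_\pi$-probability $1-o(1)$, at most $\exp(n^{0.2})$ independent candidates $\pi'$ share with $\pi$ more than $\delta N$ big blocks of size less than $a$.*

*Proof.* Let $\pi'$ be such a candidate, and let $m$ be its number of scattered classes. There are exactly $k-m$ big blocks. By Lemma 7(i), we may assume that there are at most $n^{0.05}$ mutants.

**Case 1: $m\ge\delta k$.** Pass to a subsequence on which $|M|/N\to\kappa_0$, and use the notation of Section 3.4 and Lemma 6(ii). For fixed $h\ge0$, the partition $\pi$ has $(K_h+o(1))N$ classes of size at least $a-h$. Hence $\rho_h\ge(\rho-K_h)_+-o(1)$. Also $\rho_0\ge\delta$ and $\rho\le1-\delta/2$. For $h_0\ge1$, the bracket in Lemma 6(ii) is therefore at least
$$g(\rho)+\big(\delta-(\rho-K_0)_+\big)_+-\sum_{h\ge h_0}(1-K_h)-o(1).$$
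By Lemma 5, the sum of the first two terms has a positive minimum on $[0,1-\delta/2]$. Choose $h_0$ large. By (1), after summing over the $e^{o(n)}$ profiles and big block counts, the expected number of these $\pi'$ is $e^{-\Omega(n)}$.

**Case 2: $n^{0.1}\le m<\delta k$.** By Lemma 4(i), the classes $S$ of any candidate satisfy $\sum_S2^{10(a-|S|)}=O(k)$. By Jensen's inequality, any $m$ of them have average size at least $a-\bar h$, where
$$\bar h=0.1\log_2(k/m)+O(1).$$

Let $R$ and $R'$ be the unions of the $m$ classes without a big block in $\pi$ and $\pi'$ respectively. Every vertex of $R\setminus R'$ lies in a mutant, so $|R\setminus R'|\le m$. Consequently
$$|R'\setminus R|=|R'|-|R|+|R\setminus R'|\le m(\bar h+2).$$
There are thus at most $(n+1)^{m(\bar h+3)}$ possibilities for $R\cup R'$, each of size at most $2ma$.

Enlarge each possibility to a set of $\lceil yn\rceil$ vertices, where $y=\max\{3m/k,n^{-0.3}\}$. Apply Lemma 7(ii) with unit weights on this set. For $a-a^{2/3}\le t\le a+1$, the expected number of scattered independent $t$-sets inside it is at most
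$$3\mu_ty^t\le n^{a+2-t}\cdot n^{4-0.5\log_2(k/m)}.$$
Here we used $3\mu_{a+1}\le n$, $\ \mu_{t-1}\le n\mu_t$, $\ t\ge1.9\log_2n$ and $\log_2(1/y)\ge0.3\log_2(k/m)-2$.

Disjoint sets involve disjoint sets of pairs, so these expectations multiply. The $m$ scattered classes of $\pi'$ have at most $n^m$ possible size sequences, each with average at least $a-\bar h$. The probability that such classes exist is therefore at most
$$\big(n^{2\bar h+O(1)-0.5\log_2(k/m)}\big)^m=\big(n^{O(1)-0.3\log_2(k/m)}\big)^m.$$
The implied constants do not depend on $\delta$. For small enough $\delta$ the bound is at most $n^{-m}$, so whp this case does not occur.

**Case 3: $m<n^{0.1}$.** The partition $\pi'$ is determined by its scattered classes and its mutant classes. Indeed, its other classes are the nonempty remainders of the classes of $\pi$. This gives at most $\exp(O(n^{0.1}\log^2n))$ possibilities. ∎

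## 5. From packings to colourings

Put $D=\lceil n^{0.247}\rceil$ and $D_0=n^{0.246}$.

**Theorem 9.** *Uniformly for $k\in\mathcal K$,*
$$\mathbb P\big(Y_k\ge e^D\ \text{ and }\ \chi>k+D\big)=o(1).$$

*Proof.* Write $Y=Y_k$.

**Step 1: planting the small classes.** Sample $G$. Choose $M\in\mathcal M$ with probability $B_k(M)I_M(G)/Y(G)$. Complete $M$ uniformly at random to a candidate $\pi=M\cup\sigma$, and put $H=G\setminus E(\sigma)$. There are $B_k(M)2^{e(\sigma)}$ completions, so the outcome $(G,\pi)$ has probability
$$2^{-\binom n2}\,\frac{I_M(G)\,2^{-e(\sigma)}}{Y(G)}.\tag{13}$$
Given $\pi$, the law of $G$ is the product measure $\mathbb P_M$ reweighted by the increasing function $1/Y$. By Harris's inequality,
$$\mathbb E[\varphi(H)\mid\pi]\le\mathbb E_\pi\varphi\qquad\text{for every decreasing function }\varphi.\tag{14}$$
In particular, the conclusion of Lemma 8 holds whp for $H$.

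**Step 2: planting changes $\log Y$ little.** For $t\in\{a,a+1\}$, let $\mathcal S_t$ be the collection of independent $t$-sets of $H$ that contain a pair of $E(\sigma)$. Each is scattered or a mutant. By (14) and Lemma 7 with unit weights,
$$\mathbb E|\mathcal S_t|\le n^{o(1)}(1+\mu_t/n).$$
Removing these sets from a packing that is independent in $H$ leaves one that is independent in $G$. So by (10),
$$Y(H)\le Y(G)\,(1+z_a)^{|\mathcal S_a|}(1+z_{a+1})^{|\mathcal S_{a+1}|}.$$
We have $\mathbb E|\mathcal S_{a+1}|\le n^{o(1)}$. If $x\le0$, the same bound holds for $\mathcal S_a$. If $x>0$, then $z_a\mathbb E|\mathcal S_a|\le n^{\omega+o(1)}$. Markov's inequality and (5) now show that whp $Y(H)\le e^{D_0}Y(G)$.

It therefore suffices to prove that $\mathbb P(\mathcal E)=o(1)$, where
$$\mathcal E=\big\{Y(G)\ge e^D,\ \ \chi(G)>k+D,\ \ Y(H)\le e^{D_0}Y(G)\big\}.$$

**Step 3: the density of the planted graph.** For a graph $\Gamma$ and a candidate $\pi'$, put
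$$\phi(\Gamma,\pi')=2^{\binom n2}\,\mathbb P(\mathcal E,\ H=\Gamma,\ \pi=\pi'),\qquad\Phi(\Gamma)=\sum_{\pi'}\phi(\Gamma,\pi').$$
Given $H$ and $\pi$, there are $2^{e(\sigma)}$ possibilities for $G$. So (13) gives
$$\phi(\Gamma,\pi')\le I_{\pi'}(\Gamma)\min\big\{e^{-D},\ e^{D_0}/Y(\Gamma)\big\}.\tag{15}$$
By the definition of $\Phi$, we have $\mathbb P(\mathcal E,\ \Phi(H)\le1/n)\le1/n$. It remains to show that $\mathbb P(\mathcal E,\ \Phi(H)>1/n)=o(1)$.

If a candidate $\pi'$ is independent in $H$, its monochromatic edges in $G$ all lie in $E(\sigma)$. Each can be removed by using one new colour. Hence on $\mathcal E$ every such $\pi'$ satisfies $|E(\pi')\cap E(\sigma)|>D$.

Let $\mathcal P$ be the set of pairs of candidates $(\pi,\pi')$ that satisfy this inequality and have at most $\delta N$ big blocks of size less than $a$. By Lemma 8, (14) and (15), outside an event of probability $o(1)$ we have on $\mathcal E$
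$$\Phi(H)\le e^{n^{0.2}-D}+\sum_{\pi':\,(\pi,\pi')\in\mathcal P}\phi(H,\pi').\tag{16}$$

**Step 4: the second moment.** Let $\Sigma$ be the expectation of $\mathbf 1_{\mathcal E}$ times the sum in (16). With $\Gamma$ a uniformly random graph, (15) gives
$$\Sigma=\sum_{(\pi,\pi')\in\mathcal P}\mathbb E\big[\phi(\Gamma,\pi)\phi(\Gamma,\pi')\big]\le e^{2D_0}\sum_{(\pi,\pi')\in\mathcal P}\mathbb E\Big[\frac{I_\pi I_{\pi'}}{Y^2}\Big].$$
Write $\pi'=M'\cup\sigma'$ and
$$e^*=|E(\pi)\cap E(\sigma')|+|E(M')\cap E(\sigma)|.$$
Given $I_MI_{M'}=1$, the event $I_\pi I_{\pi'}=1$ requires $e(\sigma)+e(\sigma')-e^*$ further non-edges. This event is decreasing and $Y^{-2}$ is increasing. So Harris's inequality gives
$$\mathbb E\Big[\frac{I_\pi I_{\pi'}}{Y^2}\Big]\le2^{e^*-e(\sigma)-e(\sigma')}\,\mathbb E\Big[\frac{I_MI_{M'}}{Y^2}\Big].$$
Summing over $\sigma$ and $\sigma'$ produces the weights $B_k(M)B_k(M')$. By the definition of $Y$,
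$$\sum_{M,M'}B_k(M)B_k(M')\,\mathbb E\Big[\frac{I_MI_{M'}}{Y^2}\Big]=1.$$
Consequently
$$\Sigma\le e^{2D_0}\max_{M,M'}\ \mathbb E_{\sigma,\sigma'}\big[2^{e^*};\ (\pi,\pi')\in\mathcal P\big],$$
where $\sigma$ and $\sigma'$ are independent uniform completions of $M$ and $M'$.

On $\mathcal P$, each of the pairs $(\pi,\sigma')$ and $(M',\sigma)$ has at most $\delta N$ big blocks. Together they have at least $D/a^2$ blocks, because $e^*>D$. Apply Lemma 6(i) first to $\sigma'$ with $\pi$ fixed, and then to $\sigma$ with $M'$ fixed. In both applications $T_i'=0$ for $i\ge a$. By (5) and (11), each logarithmic bound is at most
$$n^{o(1)}+n^{6\delta+\omega-x+o(1)}\le D_0.$$
Thus $\Sigma\le\exp(4D_0-D/a^2)=o(n^{-2})$. Markov's inequality and (16) complete the proof. ∎

Whp $\chi>k_-+D$, so Theorem 9 shows that whp $Y_{k_-}<e^D$. By (8),
$$\log Y_{k_+}\le\sqrt n\log^4n\quad\text{whp}.\tag{17}$$

## 6. The upper bound

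We next show that $Y_k$ is not much smaller than its first moment suggests.

**Lemma 10.** *Let $x>0$, $k\in\mathcal K$, $j+\ell\le J$ and $\ell\le\mu_{a+1}$. Assume that $\ell=0$ unless $x>1/2$. For every fixed $\varepsilon>0$, whp*
$$\log Y_k\ge\log A_k(j,\ell)-n^{2\varepsilon}\big(n^{1-x}+\ell^2/\mu_{a+1}\big).$$

*Proof.* We may assume that $\varepsilon<x$ and $j/N\to\kappa$. Put
$$\Delta=\big\lceil n^\varepsilon(n^{1-x}+\ell^2/\mu_{a+1})\big\rceil.$$

Call the case $\kappa=\kappa^*$ *critical*. In this case $\kappa^*\le0.08$, so (2) gives $x<0.121$, and hence $\ell=0$. We then begin by reducing $j$ by $\Delta\lceil\log^3n\rceil$. By (7), this changes $\log A_k$ by $O(\Delta\log^4n)$. By (3) and the definition of $j^+$, it ensures that
$$Z_j\ge\exp(\Delta\log^3n).\tag{18}$$

Write $Z=Z_{j,\ell}$. Choose a uniform packing $M$ of type $(j,\ell)$, independently of $G$, and put $H=G\setminus E(M)$. The density of $H$ with respect to the uniform law is its number of independent packings of this type, divided by $Z$. So with probability at least $1-1/n$ there are at least $Z/n$ such packings.

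Call one of them, $M'$, *bad* if it has more than $\Delta$ blocks with $M$. We claim that whp at most $Z/(2n)$ are bad. Fix $0<\delta<\min\{\varepsilon/30,\kappa^*/5\}$. In the non-critical case, require also $\delta<\kappa^*-\kappa$.

Since $T'_{a+1}=\ell^2/\mu_{a+1}$, Lemma 6(i) and (11) show that the expected number of bad $M'$ with at most $\delta N$ big blocks is at most $Ze^{-\Delta/2}$. By Lemma 6(ii) with $h_0=0$, the expected number with between $\delta N$ and $(\kappa^*-\delta)N$ big blocks is at most $Ze^{-\Omega(n)}$. This proves the claim in the non-critical case.

In the critical case, each remaining $M'$ has $m\le2\delta N$ scattered members. Its other members are mutants or members of $M$. Whp there are at most $n^{0.05}$ mutants. Let $U$ be the set of vertices not covered by $M$. By (3), the expected number of independent $a$-sets with at most three vertices outside $U$ is at most
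$$8\sum_{i\le3}n^i\binom{|U|}{a-i}2^{-\binom a2}\le n^{1-x+o(1)}.$$
So whp there are at most $\Delta/2$ of them.

Suppose that $m\ge\Delta$. Then $|M\setminus M'|\le2m$, so the scattered members of $M'$ lie in $U\cup R$, where $R$ is a union of $2m$ members of $M$. At least $s=\lceil m/2\rceil$ of them have four or more vertices in $R$.

For fixed $R$, apply Lemma 7(ii) with weight $1$ on $U$, weight $\zeta=2\delta N/m\ge1$ on $R$, and weight $0$ elsewhere. This is allowed because $m\ge n^{0.87}$. The expected number of scattered independent $a$-sets in $U\cup R$ with four or more vertices in $R$ is at most
$$2\zeta^{-4}(|U|+4\delta n)^aq_a\le\zeta^{-4}n^{1-x+13\delta+o(1)}\le\zeta^{-4}\Delta n^{-\varepsilon/2}.$$
There are $\binom j{2m}\le(\zeta/\delta)^{4s}$ choices of $R$. The probability that some choice admits $s$ disjoint such sets is therefore at most
$$\frac{(\delta^{-4}\Delta n^{-\varepsilon/2})^s}{s!}\le\big(2e\delta^{-4}n^{-\varepsilon/2}\big)^s.$$
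Summing over $m$, we see that whp every remaining $M'$ has $m<\Delta$, and hence $|M'\setminus M|\le2\Delta$. There are only $\exp(O(\Delta\log^2n))$ such packings. With (18), this proves the claim.

Thus whp at least $Z/(2n)$ packings of type $(j,\ell)$ are independent in $H$ and not bad. From each, delete the at most $\Delta$ members that contain a block. The result lies in $\mathcal M$ and is independent in $G$. Each result arises at most $\exp(O(\Delta\log^2n))$ times. By (10), the deletion reduces $B_k$ by a factor of at most $n^{2\Delta}$. Hence $Y_k(G)\ge A_k(j,\ell)\exp(-O(\Delta\log^2n))$, which proves the lemma. ∎

Define
$$L=\max_{0\le j\le j^+}\log A_{k_+}(j,0).$$
By (7) and (8), for $k\in\mathcal K$, $j\le j^+$ and $\ell\le\ell^+$,
$$\log A_k(j,\ell)\le\log A_{k_+}(j,0)+\ell\log n\le L+\ell\log n.\tag{19}$$

**Lemma 11.** *If $x\ne0$, then $L\le n^{2\lambda+o(1)}$. If $x>1/2$ and $0<\eta<x-1/2$ is fixed, then $L\le-0.1\lfloor\mu_{a+1}n^{-\eta}\rfloor\log n$ for large $n$.*

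*Proof.* Suppose that $x<0$. The empty packing gives $A_{k_+}(0,0)\le Y_{k_+}$. By (7) and (17),
$$L\le\sqrt n\log^4n+j^+\log n\le n^{1+x+o(1)}.$$

Suppose that $x>0$. By (9), the maximum defining $L$ is attained at some $j\le\min\{j^+,0.079N+1\}$, so $j\le J$. Lemma 10 with $\ell=0$, together with (17), gives $L\le n^{o(1)}(\sqrt n+n^{1-x})$.

Finally, let $x>1/2$ and $\ell=\lfloor\mu_{a+1}n^{-\eta}\rfloor$. By (2), $\kappa^*>0.08$, so $j+\ell\le J$. Now (7), Lemma 10 and (17) give
$$L+0.2\,\ell\log n\le\log A_{k_+}(j,\ell)\le n^{o(1)}\big(\sqrt n+\ell n^{-\eta}\big)=o(\ell).\qquad∎$$

**Proof of Theorem 1(a).** If $x=0$, then $2\lambda=1$ and the Shamir–Spencer bound suffices. Suppose that $x\ne0$. On $\mathcal T$, (19) and Lemma 11 give
$$\log\mathcal A(\pi^*)\le L+\ell^+\log n\le n^{2\lambda+o(1)}.$$
Off $\mathcal T$ we use $\log\mathcal A(\pi^*)\le n\log n$. By (4), $\mathbb E\log\mathcal A(\pi^*)\le n^{2\lambda+o(1)}$. Since $2\lambda\ge1/2$, Proposition 3 completes the proof. ∎

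## 7. The lower bound

Fix $0<\varepsilon<10^{-3}$. If $x>1/2$, assume also that $\varepsilon<x-1/2$. Let $t=a$ if $x\le1/2$, and $t=a+1$ otherwise. Put
$$\mu=\mu_t,\qquad w=\lfloor n^{\lambda-\varepsilon}\rfloor,\qquad b=\lceil\min\{\mu,n\}\,n^{-\varepsilon/4}\rceil,\qquad r=\lfloor\sqrt\mu\,n^{-\varepsilon/4}\rfloor.$$
Then $D\le w\le\sqrt n$ and $\mu\le n^{3/2+o(1)}$. In each of the cases $x\le0$, $0<x\le1/2$ and $x>1/2$, we have
$$rb/\mu=n^{\lambda-\varepsilon/2+o(1)}.\tag{20}$$

Let $X$ count the independent $t$-sets of $G$. Let $X'$ count the ordered pairs of them, possibly equal, that share at least two vertices. By (11),
$$\operatorname{Var}X\le\mathbb EX'\le\mu^2\sum_{i=2}^t\binom ti^2\mu_i^{-1}\le n^{o(1)}\Big(\frac{\mu^2}{n^2}+\mu\Big)=\mu n^{o(1)}.\tag{21}$$

The next lemma is a counterpart to Theorem 9.

**Lemma 12.** *Let $\mathcal N\subseteq\mathcal M$ be a deterministic set containing the empty packing, and let $Y_k^{\mathcal N}$ be its contribution to $Y_k$. Whp, for all $k\in\mathcal K$, the number of $k$-colourings with large part in $\mathcal N$ is at most $n\Pi Y_k^{\mathcal N}$.*

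*Proof.* Let $C_k$ be this number. Sum over $M\in\mathcal N$ and over all partitions $\sigma$ of the remaining vertices into $k-|M|$ classes of size less than $a$. Harris's inequality, conditional on $I_M=1$, gives
$$\mathbb E\frac{C_k}{Y_k^{\mathcal N}}\le\sum_{M,\sigma}2^{-e(\sigma)}\,\mathbb E\frac{I_M}{Y_k^{\mathcal N}}\le\Pi\sum_MB_k(M)\,\mathbb E\frac{I_M}{Y_k^{\mathcal N}}=\Pi.$$
Now use Markov's inequality and $|\mathcal K|=o(n)$. ∎

**Proposition 13.** *Let $s$ be an integer with $|s-\mathbb E\chi|\le2\sqrt n\log n$. Whp, either $\chi<s$ or both of the following hold.*

*(i) $G$ has at most $\exp(w\log^3n)$ colourings with at most $s+w$ classes.*

*(ii) Each of these colourings has at least $b$ classes of size $t$.*

*Proof.* Work on $\mathcal T\cap\{\chi\ge s\}$. By Theorem 9 we may assume that $Y_{s-D-1}<e^D$. By (8),
$$Y_k\le\exp(O(w\log^2n))\qquad(s\le k\le s+w).\tag{22}$$

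(i) Lemma 12 and (22) bound the number of colourings with large part in $\mathcal M$. On $\mathcal T$, a large part outside $\mathcal M$ is possible only if $x>0$ and its type satisfies $0.0799N\le j\le j^+$. In that case $L+\ell^+\log n\le o(N)$ by Lemma 11. So (9) and (19) give $A_k(j,\ell)\le e^{-\Omega(N)}$. By the first moment bound, whp no such colouring exists.

(ii) There are three cases.

*Suppose that $0<x\le1/2$.* By (7), there is a constant $\eta\in(0,\kappa^*)$ such that $A_{k_+}(j+1,0)\ge2A_{k_+}(j,0)$ for $j\le\eta N$. Since $b=o(N)$, (19) and Lemma 11 give $A_k(j,\ell)\le e^{-\Omega(N)}$ for $j\le b$. Whp no such colouring exists.

*Suppose that $x>1/2$.* Apply Lemma 11 with $\eta=\varepsilon/8$. For $\ell\le b$, (19) gives $\log A_k(j,\ell)\le L+b\log n\le-\sqrt n$. Again, whp no such colouring exists.

*Suppose that $x\le0$.* By (21), whp $X\sim\mu$, and the expected number of intersecting pairs of independent $a$-sets is at most $\mathbb EX'+\mu^2a^2/n\le\mu n^{o(1)}$. By Turán's theorem, whp there are at least $\mu n^{-\varepsilon/8}$ disjoint independent $a$-sets.

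A packing with at most $3b$ members meets at most $3b(a+1)$ of these sets, which is fewer than half of them. Adding any of the others to an independent packing gives an independent packing. On $\mathcal T$ this lies in $\mathcal M$, because $J=j^+$. By Lemma 4(iii), the addition multiplies $B_k$ by $\Omega(N/\mu)\ge n^{-o(1)}$.

Let $Y_k^{(i)}$ be the contribution to $Y_k$ of packings with $i$ members. Double counting gives
$$(i+1)Y_k^{(i+1)}\ge\mu n^{-\varepsilon/8-o(1)}\,Y_k^{(i)}\qquad(i\le3b).$$
So $Y_k^{(i+1)}\ge2Y_k^{(i)}$ in this range, and $\sum_{i\le2b}Y_k^{(i)}\le2^{1-b}Y_k$. Here $b\ge n^{3/4}$. By (22) and Lemma 12, whp none of the colourings in question has a large part with at most $2b$ members. At most $\ell^+\le b$ members have size $a+1$, so at least $b$ have size $a$. ∎

**Proof of Theorem 1(b).** Given $G$, choose $S_1,\dots,S_r$ independently and uniformly from its independent $t$-sets. Resample every pair inside these sets with probability $1/2$, obtaining a graph $\widetilde G\supseteq G$. If $X=0$, put $\widetilde G=G$.

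We first compare the laws of $\widetilde G$ and $G$. By (21), whp $|X-\mu|\le\sqrt\mu\,n^{\varepsilon/8}$ and $X'\le\mu n^{\varepsilon/4}$. In that case $X^r\sim\mu^r$ and $r^2X'/X^2=o(1)$. Let $\mathcal G$ be the event that these two bounds hold and that no two of the $S_i$ share a pair. Then $\mathbb P(\mathcal G)=1-o(1)$.

An outcome $(\widetilde G,S_1,\dots,S_r)$ determines $G$. If it belongs to $\mathcal G$, its probability is
$$2^{-\binom n2}X^{-r}2^{-r\binom t2}=(1+o(1))\,2^{-\binom n2}\binom nt^{-r}.$$
So this tuple is within total variation distance $o(1)$ of a uniformly random graph together with $r$ uniformly random $t$-sets, all chosen independently. In particular, the law of $\widetilde G$ is within distance $o(1)$ of that of $G$, and whp no $S_i$ is independent in $\widetilde G$.

Now let $s$ be as in Proposition 13, and suppose that (i) and (ii) hold. By (20), the conditional probability that some colouring of $G$ with at most $s+w$ classes has none of the $S_i$ as a class is at most
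$$\exp\big(w\log^3n-rb/X\big)=o(1).$$
Every colouring of $\widetilde G$ is a colouring of $G$, and whp none of them has any $S_i$ as a class. Hence, outside an event of probability $o(1)$, $\chi(G)\ge s$ implies $\chi(\widetilde G)>s+w$. Therefore
$$\mathbb P(\chi\ge s)\le\mathbb P\big(\chi(\widetilde G)>s+w\big)+o(1)=\mathbb P(\chi>s+w)+o(1).$$
That is, $\mathbb P(s\le\chi\le s+w)=o(1)$. For all other integers $s$ this follows from the Shamir–Spencer bound. Since $\lambda(n)\to\lambda$ and $\varepsilon$ is arbitrarily small, Theorem 1(b) follows. ∎

**Proof of Corollary 2.** We use a coupling due to Scott (see [7]). Generate the two random graphs as initial segments of one random ordering of the pairs. Whp they differ by at most $n\log n$ edges, and the sparser one has independence number $O(\log n)$.

An optimal colouring of the sparser graph then has $O(n\log n)$ monochromatic pairs. The additional edges include $O(\log^2n)$ of these pairs in conditional expectation, and each costs at most one new colour. So whp the two chromatic numbers differ by at most $\log^3n$, and the corollary follows from Theorem 1. ∎

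## References

1. N. Alon and J. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.
2. R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, *Ann. of Math.* 194 (2021).
3. B. Bollobás, How sharp is the concentration of the chromatic number?, *Combin. Probab. Comput.* 13 (2004).
4. K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, *Ann. of Math.* 194 (2021).
5. A. Heckel, Sharp concentration of the equitable chromatic number of dense random graphs, arXiv:1712.07407.
6. A. Heckel, The chromatic number of dense random graphs, *Random Structures Algorithms* 53 (2018), 140–182.
7. A. Heckel, Non-concentration of the chromatic number of a random graph, *J. Amer. Math. Soc.* 34 (2021), 245–260.
8. A. Heckel and K. Panagiotou, Colouring random graphs: Tame colourings, arXiv:2306.07253.
9. A. Heckel and O. Riordan, How does the chromatic number of a random graph vary?, *J. London Math. Soc.* 108 (2023), 1769–1815.
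10. E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.
11. S. Petkov, A full-sequence quantitative gap between the chromatic and cochromatic numbers of a random graph, arXiv:2608.30604.
12. O. Riordan, seminar on joint work with R. Morris, University of Oxford, 18 February 2025, https://www.maths.ox.ac.uk/node/70763.
13. A. Schertzer, The order of free energy fluctuations in the critical Sherrington–Kirkpatrick model revisited, arXiv:2606.21360.
14. E. Shamir and J. Spencer, Sharp concentration of the chromatic number on random graphs $G_{n,p}$, *Combinatorica* 7 (1987), 121–129.
15. Z. Yan, Exponential tails for factors and the chromatic number of random graphs, arXiv:2609.12700.
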